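\documentclass[onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Aff}{\mathrm{Aff}}

\begin{document}
\title{Bilinear Graphs, Affine Sources, and Low-Error Two-Source Extractors for Min-Entropy $n^{5/6+o(1)}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study bipartite graphs defined by bilinear maps over the binary field and use them to construct two-source extractors. We show that a bilinear map with few output bits, applied to two independent weak sources, behaves like a mixture of affine sources. The dimensions of these affine sources can be bounded from below by an orthogonality argument for bicliques. As an application, for all $\epsilon$ and all $k\ge Cn^{5/6}\log^{5/2}(n/\epsilon)$, we give a function, computable in time polynomial in $n$, that extracts $\lfloor0.99k\rfloor$ bits with error $\epsilon$ from two independent $n$-bit sources of min-entropy $k$. In particular, the error is $2^{-n^{\Omega(1)}}$ when $k=n^{0.84}$. This settles the problem of constructing two-source extractors with negligible error at a polynomially small entropy rate. The earlier constructions with negligible error known to us require min-entropy linear in $n$. The proofs combine linear algebra with entropy inequalities, among them the entropic polynomial Freiman--Ruzsa theorem.
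\end{abstract}

\section{Introduction}

Let $G$ be a bipartite graph whose two sides are copies of $\{0,1\}^n$. For nonempty $\calA,\calB\subseteq\{0,1\}^n$, let $\rho(G[\calA,\calB])$ be the fraction of the pairs in the rectangle $\calA\times\calB$ that are edges. A rectangle of density one is a biclique. The extreme densities at scale $2^k$ are
\[
\overline\Gamma(k):=\max_{|\calA|=|\calB|=2^k}\rho(G[\calA,\calB]),\qquad
\underline\Gamma(k):=\min_{|\calA|=|\calB|=2^k}\rho(G[\calA,\calB]).
\]
For a random graph, a union bound shows that both lie within $\epsilon$ of $1/2$ once $k\ge\log n+2\log(1/\epsilon)+O(1)$. The difficulty is to find such a graph whose adjacency relation can be computed efficiently.

The problem is usually stated in terms of random variables. An $(n,k)$-\emph{source} is a random variable on $\{0,1\}^n$ that takes each value with probability at most $2^{-k}$; we also say that it has min-entropy at least $k$. Two distributions are $\epsilon$-\emph{close} if their total variation distance is at most $\epsilon$. A function
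\[
\Ext:\{0,1\}^n\times\{0,1\}^n\to\{0,1\}^m
\]
is a $(k,\epsilon)$ \emph{two-source extractor} if $\Ext(X,Y)$ is $\epsilon$-close to uniform for all independent $(n,k)$-sources $X,Y$. We take $k$ to be an integer. Every $(n,k)$-source is then a mixture of uniform distributions on sets of size $2^k$, so only these need to be checked. In particular, an extractor with $m=1$ is the same as a graph with $\frac12-\epsilon\le\underline\Gamma(k)\le\overline\Gamma(k)\le\frac12+\epsilon$.

A construction is \emph{explicit} if one deterministic algorithm, given the parameters and the two inputs, computes the output in time polynomial in $n$. The error is \emph{negligible} if $\epsilon=n^{-\omega(1)}$. Our subject is the following question: is there an explicit two-source extractor with negligible error for $k=n^{1-\Omega(1)}$, or even for some $k=o(n)$? We show that there is one for $k=n^{5/6+o(1)}$.

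\subsection{Motivations}

There are three reasons for studying this question.
\begin{enumerate}
\item Two independent sources form one of the basic models of imperfect randomness \cite{CG}. Cryptographic uses of the extracted bits require negligible error, and the constructions that work at low entropy do not provide it.
\item In graph terms, small error means that the density is pinned down very precisely on every large rectangle. This asks for much more than the absence of large bicliques and independent sets.
\item Linear algebra is well suited to exact bicliques, but it says little about rectangles that are only slightly too dense. It is useful to know when a dimension count also controls such rectangles.
\end{enumerate}

\subsection{Related Works}

Chor and Goldreich \cite{CG} showed that the inner product is an extractor with exponentially small error at every entropy rate $k/n$ above $1/2$. Bourgain \cite{Bou05} went slightly below $1/2$, and Lewko \cite{Lew} reached every rate above $4/9$. Raz \cite{Raz} allowed one source to have very small entropy, provided that the other has rate above $1/2$. Chattopadhyay and Zuckerman \cite{CZ} reached polylogarithmic min-entropy, and Li \cite{Li23} reached $O(\log n)$. In this line of work the running time grows polynomially with $1/\epsilon$, so the error is not negligible. The low-error problem is the subject of \cite{BCDLT}, which gives a conditional construction, and of \cite{BCDT}, which constructs condensers. The closest earlier work is a recent paper of Li \cite{Li26}, which gives asymptotically optimal two-source extractors for every constant entropy rate.

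Ben-Sasson and Ron-Zewi \cite{BZ} were the first to derive two-source extractors from affine extractors and the polynomial Freiman--Ruzsa (PFR) conjecture. They did so through \emph{approximate duality}, which passes from a bias of the inner product to an exact linear structure; see also \cite{BLR,Lov}. Approximate duality is used in \cite{Li26} as well, and our Theorem \ref{thm:bias} is a tool of the same kind. The PFR conjecture was proved by Gowers, Green, Manners, and Tao \cite{GGMT}. Entropic consequences for sums of moderate doubling appear in \cite{CoZ,Park}.

A related use of linear spans appears in the work of Yu, Anantharam, and Chen \cite{YAC} on type graphs. To bound a biclique, they replace its two sides by their linear spans. These spans are orthogonal, so their dimensions add up to at most the ambient dimension, and this count is then combined with entropy inequalities. They also show that nearly complete subgraphs can be much larger than exact bicliques, so the argument does not extend to them as it stands.

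\subsection{Main Contributions}

The main result is Theorem \ref{thm:main}, an explicit $(k,\epsilon)$ two-source extractor for $k\ge Cn^{5/6}\log^{5/2}(n/\epsilon)$. Like \cite{YAC}, we replace a rectangle by the pair of subspaces that it spans. The proof has three steps.

First, we extend this replacement from bicliques to arbitrary large rectangles. An entropy inequality (Proposition \ref{prop:entropy}) shows that on suitably spread sets the bias of a bilinear form is controlled by its rank on the two spans. It follows that every large rectangle splits into pieces on which a given bilinear map looks like an affine source (Theorem \ref{thm:decomp}).

Second, the dimension of this affine source is governed by exact bicliques, because a linear relation among its coordinates makes two subspaces orthogonal. We give an explicit bilinear map for which a dimension count like that of \cite{YAC} excludes all such relations within one block of coordinates (Proposition \ref{prop:map}).

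Third, we extract from the resulting affine source. Here we adapt Rao's method of merging rows in pairs \cite{Rao09}. Other borrowed techniques are credited where they are used.

\subsection{Notation}

Logarithms and entropies are to the base $2$, and $D(\cdot\|\cdot)$ is the relative entropy. We write $\F:=\F_2$ and identify $\{0,1\}^n$ with $\F^n$. Vector spaces are finite dimensional, and are over $\F$ unless another field is named. The quotient map by a subspace $V$ is $\pi_V$. For a nonempty set $\calA\subseteq\F^n$, put
\[
U_{\calA}:=\mathrm{span}\{x+x':x,x'\in\calA\}.
\]
An \emph{affine source} is a random variable that is uniform on a coset of a subspace. This subspace is its \emph{direction}, and the dimension of the source is that of its direction. All implied constants are absolute.

\section{Bilinear Graphs}

In this section we relate the behavior of a bilinear map on a rectangle to its behavior on the subspaces spanned by the rectangle.

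\subsection{Spread Distributions}

Let $\bX=(X_1,\dots,X_t)$ be a tuple of random vectors in a common vector space, with an arbitrary joint distribution. For $\bc\in\F^t$ put $S_{\bc}:=\sum_ic_iX_i$. With $\lambda:=1/2000$, define
\begin{align*}
a(\bX)&:=2^{-t}\sum_{\bc\in\F^t}H(S_{\bc}),\\
\Psi(\bX)&:=\min_{V,\,x_1,\dots,x_t}\Big\{\dim V+\lambda\log\frac1{\P(X_i\in x_i+V\text{ for all }i)}\Big\},
\end{align*}
where $V$ ranges over subspaces. The next proposition says that if a typical subset sum has small entropy, then with fair probability all the summands lie in fixed cosets of one small subspace. It is proved in Appendix \ref{app:entropy}.

\begin{prop}\label{prop:entropy}
For every $t$ and every $\bX$, we have $\Psi(\bX)\le\frac65\,a(\bX)$.
\end{prop}

Let $0<\alpha\le1$. A distribution $\mu$ on an $r$-dimensional space is $\alpha$-\emph{spread} if
\[
\mu(x+V)\le2^{-\alpha(r-\dim V)}
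\]
for every coset $x+V$ of every subspace. Surjective linear maps preserve this property, since taking preimages preserves codimension. The following theorem is proved in Appendix \ref{app:bias}. Throughout, $c_0:=10^{-7}$.

\begin{thm}\label{thm:bias}
Let $X,Y$ be independent random vectors in $\F^r$ with $\alpha$-spread distributions. Then for all $f_1,f_2:\F^r\to[-1,1]$,
\[
\big|\E f_1(X)f_2(Y)(-1)^{\langle X,Y\rangle}\big|\le2^{-c_0\alpha^2r}.
\]
\end{thm}

\begin{rem}\label{rem:sharp}
The order $\alpha^2r$ is best possible. Let the coordinates of $X$ and $Y$ be independent and equal to $1$ with probability $p=1-2^{-\alpha}$, where $\alpha\le1/2$. On a coset of codimension $j$, some $j$ coordinates are determined by the others, so both distributions are $\alpha$-spread. The bias of $\langle X,Y\rangle$ is $(1-2p^2)^r=2^{-\Theta(\alpha^2r)}$.
\end{rem}

A nonempty set $\calA\subseteq\F^n$ is called $\alpha$-spread if, for $x_0\in\calA$, the uniform distribution on $\calA+x_0$ is $\alpha$-spread in the space $U_{\calA}$. The choice of $x_0$ is immaterial.

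\begin{cor}\label{cor:bias}
Let $X,Y$ be independent and uniform on $\alpha$-spread sets $\calA,\calB\subseteq\F^n$. If a bilinear form $\beta$ on $\F^n\times\F^n$ has rank $r$ on $U_{\calA}\times U_{\calB}$, then $|\E(-1)^{\beta(X,Y)}|\le2^{-c_0\alpha^2r}$.
\end{cor}

\begin{IEEEproof}
There are surjective linear maps $\sigma:U_{\calA}\to\F^r$ and $\sigma':U_{\calB}\to\F^r$ with $\beta(u,u')=\langle\sigma u,\sigma'u'\rangle$ on $U_{\calA}\times U_{\calB}$. Fix $(x_0,y_0)\in\calA\times\calB$. On $\calA\times\calB$,
\begin{equation}\label{eq:split}
\beta(x,y)=\langle\sigma(x+x_0),\sigma'(y+y_0)\rangle+\beta(x,y_0)+\beta(x_0,y)+\beta(x_0,y_0).
\end{equation}
Apply Theorem \ref{thm:bias} to $\sigma(X+x_0)$ and $\sigma'(Y+y_0)$. For $f_1$ and $f_2$ take the conditional expectations of $(-1)^{\beta(X,y_0)}$ and $(-1)^{\beta(x_0,Y)}$ given these two vectors.
\end{IEEEproof}

\subsection{Decomposition into Affine Sources}

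We next pass from one form to several, and from spread sets to arbitrary large sets. The proof is in Appendix \ref{app:decomp}.

\begin{thm}\label{thm:decomp}
Let $b:\F^n\times\F^n\to\F^M$ be bilinear. Let $k\le n$ and $r_0$ be positive integers with $8(M+1)r_0\le k$, and put $\alpha:=k/(4n)$. Let $\calA_0,\calB_0\subseteq\F^n$ have size $2^k$. Then all but a fraction $2(M+1)2^{-r_0}$ of $\calA_0\times\calB_0$ can be partitioned into rectangles $\calA\times\calB$ with the following properties. Here $(X,Y)$ is uniform on $\calA\times\calB$, and $R^*$ is uniform on the affine hull of $b(\calA\times\calB)$.
\begin{enumerate}
\item Both $U_{\calA}$ and $U_{\calB}$ have dimension at least $k/2$.
\item The direction of $R^*$ contains $b(u,u')$ for all $u\in U_{\calA}$ and $u'\in U_{\calB}$.
\item For every affine subspace $\calS\subseteq\F^M$,
\[
\big|\P(b(X,Y)\in\calS)-\P(R^*\in\calS)\big|\le2^{-c_0\alpha^2r_0}.
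\]
\end{enumerate}
\end{thm}

\subsection{A Bilinear Map without Large Bicliques}\label{sec:map}

Let $8\le k\le n$ and $1\le\ell\le k/8$. Put $h:=\lfloor k/8\rfloor$, and let $K$ be the least power of two with $K\ge8n/h$. Then
\begin{equation}\label{eq:K}
64n/k\le K\le256n/k,\qquad5hK<80n.
\end{equation}
Let $q=2^e$ be the least power of two above $80n$, and let $\gamma$ generate the multiplicative group of $\F_q$. Regard $x\in\F^n$ as the polynomial of degree less than $n$ with coefficient vector $x$. For $0\le i<K$, define $b_i:\F^n\times\F^n\to\F_q^{\ell}$ by
\begin{equation}\label{eq:map}
b_i(x,y):=\Big(\sum_{s=0}^{5h-1}\gamma^{sj}\,x(\gamma^{5hi+s})\,y(\gamma^{5hi+s})\Big)_{0\le j<\ell}.
\end{equation}
After a basis of $\F_q$ over $\F$ is fixed, $b:=(b_0,\dots,b_{K-1})$ is a bilinear map into $\F^M$, where $M=K\ell e$. Its key property is proved in Appendix \ref{app:map}.

\begin{prop}\label{prop:map}
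Let $U,U'\subseteq\F^n$ be subspaces of dimension at least $k/2$. Then there is an $i$ such that the vectors $b_i(u,u')$, with $u\in U$ and $u'\in U'$, span $\F_q^\ell$ over $\F_q$. Hence, for every $\ell'\le\ell$, their projections onto the first $\ell'$ entries span a space of dimension at least $\ell'$ over $\F$.
\end{prop}

\section{Two-Source Extractors}

We now state the main result.

\begin{thm}\label{thm:main}
There is an absolute constant $C$ such that, whenever $0<\epsilon\le1/2$ and
\[
Cn^{5/6}\log^{5/2}(n/\epsilon)\le k\le n,
\]
there is an explicit $(k,\epsilon)$ two-source extractor with $\lfloor0.99k\rfloor$ output bits.
\end{thm}

Keeping one output bit gives the following statement about graphs.

\begin{cor}
Fix $0<\eta<1/6$ and let $k=\lceil n^{5/6+\eta}\rceil$. For all large $n$, there is an explicit bipartite graph with $2^n$ vertices on each side for which both $\overline\Gamma(k)$ and $\underline\Gamma(k)$ are within $2^{-\Omega(n^{2\eta/5})}$ of $1/2$.
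\end{cor}

\begin{rem}
When $k/n$ is constant, our error is not exponentially small in $n$. So Theorem \ref{thm:main} does not replace the results of \cite{Bou05,Lew,Li26} in that range. The gain is in the range $k=o(n)$.
\end{rem}

\subsection{Two Known Ingredients}

Bourgain \cite{Bou07} (see also \cite{Li11}) proved that for every $\delta>0$ there is a $c>0$ with the following property. For all large $L$, some explicit function $\F^L\to\F^{\lfloor cL\rfloor}$ sends every affine source of dimension at least $\delta L$ to a distribution that is $2^{-cL}$-close to uniform. Taking $\delta=1/4$ and truncating the output gives the form that we need.

\begin{lem}\label{lem:aff}
There is a positive integer $g$ such that for all large $d$, with $L:=2gd$, some explicit function $\Aff:\F^L\to\F^d$ sends every affine source of dimension at least $L/4$ to a distribution that is $2^{-d}$-close to uniform.
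\end{lem}

The second ingredient is the condenser of Guruswami, Umans, and Vadhan \cite{GUV}, in the linear form noted by Cheraghchi \cite{Che}.

\begin{lem}\label{lem:guv}
Let $M,g$ be positive integers and let $d$ be a positive even integer. There are linear maps $\Phi_w:\F^M\to\F^{gd}$, indexed by $w\in\F^d$ and computable in time polynomial in $M,g,d$, with the following property. If $V\subseteq\F^M$ is a subspace with $\dim V\ge gd/2$, then $\dim\Phi_w(V)\ge gd/2$ for all but at most $2Mg2^{d/2}$ values of $w$.
\end{lem}

\begin{IEEEproof}
Identify $\F^d$ with the field $\F_{2^d}$, and $\F^M$ with the binary polynomials of degree less than $M$. Let $p:=2^{d/2}$, and let $E$ be irreducible of degree $M$ over $\F_{2^d}$. Both the field and $E$ can be found in deterministic polynomial time \cite{Sho}. Put
\[
\Phi_w(f):=\big((f^{p^i}\bmod E)(w)\big)_{0\le i<g}.
\]
This map is $\F$-linear because $p$ is a power of two. By \cite[Theorem 3.3]{GUV}, every set $\calS$ of at most $p^g$ polynomials of degree less than $M$ satisfies
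\[
\sum_w|\Phi_w(\calS)|\ge\big(2^d-(M-1)(p-1)g\big)|\calS|.
\]
Take for $\calS$ a subspace of $V$ of dimension $gd/2$. If $\Phi_w$ is not injective on $\calS$, then $|\Phi_w(\calS)|\le|\calS|/2$. So this happens for at most $2Mpg$ values of $w$.
\end{IEEEproof}

\subsection{The Construction}\label{sec:construction}

We first build an extractor with a short output. Let $C_1$ be a large absolute constant, and suppose that $d$ is even and
\begin{equation}\label{eq:range}
d\ge C_1\log n,\qquad C_1n^{5/6}d^{5/2}\le k\le n,\qquad n\ge2.
\end{equation}
Let $g$ and $L=2gd$ be as in Lemma \ref{lem:aff}, and let $K$ and $e$ be as in Section \ref{sec:map}. Let $d'$ be the least even integer with $2^{d'/2}>2L^2e$. Put
\[
g':=\lceil L/(2d')\rceil,\qquad P:=K2^{d'},\qquad\ell:=2PL,\qquad M:=K\ell e.
\]
Since $d'=O(\log d)$, we have $L/2\le g'd'\le L$. We check in Appendix \ref{app:short} that $\ell\le k/8$, so the map $b$ in \eqref{eq:map} is defined.

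We use Lemma \ref{lem:guv} twice. With parameters $(M,g,d)$ it gives maps $\Phi_w:\F^M\to\F^{L/2}$. With parameters $(Le,g',d')$ it gives maps $\Phi'_{w'}$, whose outputs we pad with zeros to length $L$.

Given $z=(z_0,\dots,z_{K-1})\in(\F_q^\ell)^K=\F^M$, we label a complete binary tree whose $P$ leaves are the pairs $(i,w')$ with $0\le i<K$ and $w'\in\F^{d'}$. Each node applies a linear map $\F^M\to\F^L$, called its \emph{query}, to $z$. The result is its \emph{answer}, and its \emph{label} is the image of the answer under $\Aff$. The queries are as follows.
\begin{enumerate}
\item The leaf $(i,w')$ applies $\Phi'_{w'}$ to the first $L$ entries of $z_i$.
\item A node whose children have labels $w_1,w_2$ applies $z\mapsto(\Phi_{w_1}(z),\Phi_{w_2}(z))$.
\end{enumerate}
Let $T(z)\in\F^d$ be the label of the root, and define
\[
\Ext_0(x,y):=T(b(x,y)).
\]
The following proposition is proved in Appendix \ref{app:short}.

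\begin{prop}\label{prop:short}
If $C_1$ is large enough and \eqref{eq:range} holds, then $\Ext_0$ is an explicit $(k,2^{-d/4})$ two-source extractor with $d$ output bits.
\end{prop}

\subsection{Increasing the Output Length}

The last step is standard. It rests on an observation of Barak, recorded in \cite{Rao07}.

\begin{IEEEproof}[Proof of Theorem \ref{thm:main}]
By \cite[Theorem 1.5]{GUV}, there is an explicit function $\mathrm{SExt}:\F^n\times\F^s\to\F^{\lfloor0.99k\rfloor}$ with $s=O(\log(n/\epsilon))$ and the following property: $\mathrm{SExt}(Y,W)$ is $\epsilon/2$-close to uniform whenever $Y$ is an $(n,k)$-source and $W$ is uniform and independent of $Y$.

Choose an even $d=O(\log(n/\epsilon))$ with $d\ge C_1\log n$ and $d\ge4(s+\log(4/\epsilon))$. Put $k_0:=\lfloor k/2\rfloor$. If $C$ is large enough, then \eqref{eq:range} holds with $k_0$ in place of $k$, and $k-k_0\ge d$. Let $E_0$ consist of the first $s$ bits of the extractor that Proposition \ref{prop:short} gives for $k_0$.

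Let $X,Y$ be independent $(n,k)$-sources. For each $w\in\F^s$, fewer than $2^{k_0}$ strings $y$ satisfy
\[
\P(E_0(X,y)=w)>2^{-s}+2^{-d/4}.
\]
Otherwise $X$ and a uniform choice among these strings would contradict Proposition \ref{prop:short}. The probability that $Y$ is such a string for some $w$ is therefore at most $2^{s+k_0-k}\le\epsilon/4$. For every other $y$, the variable $E_0(X,y)$ is within $2^{s-d/4}\le\epsilon/4$ of uniform. Hence $(Y,E_0(X,Y))$ is $\epsilon/2$-close to $(Y,W)$. It follows that $\mathrm{SExt}(Y,E_0(X,Y))$ is $\epsilon$-close to uniform.
\end{IEEEproof}

\section{Concluding Remarks}

We have constructed two-source extractors with error $2^{-n^{\Omega(1)}}$ for every min-entropy $n^{5/6+\eta}$. We have not reached negligible error for smaller min-entropy, and in particular the polylogarithmic case is not settled here.

The exponent comes from the condition $8(M+1)r_0\le k$ in Theorem \ref{thm:decomp}. Apart from logarithmic factors, our construction has $M=(n/k)^2$ and $r_0=(n/k)^3$. The decomposition removes forms of low rank one at a time, and removing several at once might lower the exponent. Going below $n^{1/2}$ seems to need another idea. By Remark \ref{rem:sharp}, spreadness with $\alpha$ of order $k/n$ does not force the bias of a bilinear form to be small when $k^2<n$.

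\appendices

\section{Proof of Proposition \ref{prop:entropy}}\label{app:entropy}

The proof conditions on a few random subset sums. Either this lowers the entropy of a fresh subset sum, or three sums that add up to zero are nearly pairwise independent. The second case is treated as in the last step of \cite{GGMT}. Repeated conditioning with geometric decay was used for trilinear forms by Lampert \cite{Lam}.

The entropic Ruzsa distance of two random vectors is
\[
\dd[A;B]:=H(A'+B')-\tfrac12H(A)-\tfrac12H(B)\ge0,
\]
where $A',B'$ are independent copies of $A,B$. We use two results from \cite{GGMT}.

\begin{lem}[Entropic PFR theorem, {\cite[Theorem 1.8]{GGMT}}]\label{lem:pfr}
For any random vectors $A,B$ in a vector space over $\F$, there is a subspace $V$ such that $\dd[A;Z_V]+\dd[B;Z_V]\le11\,\dd[A;B]$, where $Z_V$ is uniform on $V$.
\end{lem}

\begin{lem}[Entropic Balog--Szemer\'edi--Gowers lemma, {\cite[Lemma A.2]{GGMT}}]\label{lem:bsg}
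For jointly distributed $A,B$ and $Z:=A+B$,
\[
\sum_z\P(Z=z)\,\dd[(A|Z=z);(B|Z=z)]\le3I(A;B)+2H(Z)-H(A)-H(B).
\]
\end{lem}

We have $2\dd[A;Z_V]=2H(\pi_VA)+\dim V-H(A)$ and $H(A)\le H(\pi_VA)+\dim V$. So the subspace in Lemma \ref{lem:pfr} satisfies
\begin{equation}\label{eq:pfr}
H(\pi_VA)\le22\,\dd[A;B],\qquad\dim V\le H(A)+22\,\dd[A;B].
\end{equation}

We also need two properties of $\Psi$. Let $W$ be a function of $\bX$. For each value $w$, the definition gives $\Psi(\bX)\le\lambda\log(1/\P(W=w))+\Psi(\bX|W=w)$. Averaging over $w$ yields
\begin{equation}\label{eq:cond}
\Psi(\bX)\le\lambda H(W)+\sum_w\P(W=w)\Psi(\bX|W=w).
\end{equation}
Taking preimages of subspaces shows that, for every subspace $V$,
\begin{equation}\label{eq:quot}
\Psi(\bX)\le\dim V+\Psi(\pi_V\bX),
\end{equation}
where $\pi_V$ acts on each component.

Fix $t$. The choice $V=0$ gives $\Psi(\bX)\le\lambda\sum_iH(X_i)\le2^ta(\bX)$. Hence there is a least finite constant $C^*$ such that $\Psi\le C^*a$ for all $t$-tuples in all vector spaces. We may assume that $C^*>1$.

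Fix $\bX$ and write $a:=a(\bX)$. Let $\bc,\bc',\bc''$ be independent and uniform in $\F^t$. Below, entropies are computed for fixed values of these vectors, and $\E$ averages over them. Put
\[
a_1:=\E H(S_{\bc}|S_{\bc'}),\qquad a_2:=\E H(S_{\bc}|S_{\bc'},S_{\bc''}),\qquad\kappa:=a-a_2.
\]
Then $a\ge a_1\ge a_2$. We bound $\Psi(\bX)$ in two ways.

\emph{First bound:} Apply \eqref{eq:cond} with $W=(S_{\bc'},S_{\bc''})$. Use $\Psi\le C^*a$ for each conditional distribution, and average over $\bc',\bc''$. This gives
\begin{equation}\label{eq:first}
\Psi(\bX)\le2\lambda a+C^*(a-\kappa).
\end{equation}

\emph{Second bound:} Put $A:=S_{\bc}$ and $B:=S_{\bc+\bc'}$, so that $A+B=S_{\bc'}$. For each value $z$ of $S_{\bc'}$, let
\[
\Delta(\bc,\bc',z):=\dd[(A|S_{\bc'}=z);(B|S_{\bc'}=z)].
\]
From now on, $\E$ also averages over $z$ according to the distribution of $S_{\bc'}$. The vectors $\bc$, $\bc+\bc'$, and $\bc'$ are uniform and pairwise independent. Hence Lemma \ref{lem:bsg} gives
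\[
\E\Delta\le3(a-a_1)+2a-a-a\le3\kappa.
\]
By \eqref{eq:pfr}, there is a subspace $V=V(\bc,\bc',z)$ with
\[
H(\pi_VS_{\bc}|S_{\bc'}=z)\le22\Delta,\qquad\dim V\le H(S_{\bc}|S_{\bc'}=z)+22\Delta.
\]
In particular, $\E\dim V\le a+66\kappa$.

The same subspace also reduces the entropy of a fresh sum. Since $S_{\bc''}=S_{\bc''+\bc}+S_{\bc}$, we have
\begin{align*}
H(\pi_VS_{\bc''}|S_{\bc'}=z)
&=I(\pi_VS_{\bc''};\pi_VS_{\bc''+\bc}|S_{\bc'}=z)+H(\pi_VS_{\bc''}|\pi_VS_{\bc''+\bc},S_{\bc'}=z)\\
&\le I(S_{\bc''};S_{\bc''+\bc}|S_{\bc'}=z)+22\Delta.
\end{align*}
The triple $(\bc'',\bc''+\bc,\bc')$ is uniform, so the mutual information in the last line has average $a_1-a_2\le\kappa$. As $V$ does not depend on $\bc''$, it follows that
\[
\E\,a(\pi_V\bX|S_{\bc'}=z)\le67\kappa.
\]
Now apply \eqref{eq:cond} with $W=S_{\bc'}$, then \eqref{eq:quot}, and then $\Psi\le C^*a$. After averaging, we obtain
\begin{equation}\label{eq:second}
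\Psi(\bX)\le\lambda a+a+66\kappa+67C^*\kappa.
\end{equation}

Use \eqref{eq:first} if $\kappa\ge2\lambda a$, and \eqref{eq:second} otherwise. Since $\bX$ was arbitrary, the minimality of $C^*$ gives
\[
C^*\le\max\{C^*-2\lambda(C^*-1),\ 1+133\lambda+134\lambda C^*\}.
\]
The first expression is less than $C^*$. Therefore $C^*\le(1+133\lambda)/(1-134\lambda)=2133/1866<6/5$.

\section{Proof of Theorem \ref{thm:bias}}\label{app:bias}

Let $\mu$ be the distribution of $X$, and put $t:=\lceil1000/\alpha\rceil\le1001/\alpha$. Let $Z:=X_1+\dots+X_{2t}$, where the $X_i$ are independent copies of $X$. We first show that
\begin{equation}\label{eq:mix}
\P(Z=0)\le2^{-0.8r}.
\end{equation}

Write $\P(Z=0)=2^{-s}$; this probability is positive. Let $Q$ be the distribution of $(X_1,\dots,X_{2t})$ conditioned on $Z=0$. Then $Q\le2^s\mu^{2t}$ pointwise, and $D(Q\|\mu^{2t})=s$. Under $Q$, the sum of the $X_i$ over a set $\mathcal I$ equals their sum over the complement of $\mathcal I$. It is thus a function of each of the two subtuples, and so
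\[
H_Q\Big(\sum_{i\in\mathcal I}X_i\Big)\le I_Q\big((X_i)_{i\in\mathcal I};(X_i)_{i\notin\mathcal I}\big)\le D(Q\|\mu^{2t})=s.
\]
Proposition \ref{prop:entropy}, applied to $Q$, gives a subspace $V$ and an event $\mathcal E=\prod_i(x_i+V)$ with
\[
\dim V+\lambda\log(1/Q(\mathcal E))\le\tfrac65s.
\]
By spreadness, $Q(\mathcal E)\le2^{s-2t\alpha(r-\dim V)}$. Since $2\lambda t\alpha\ge1$, we get
\[
r\le\dim V+2\lambda t\alpha(r-\dim V)\le(\tfrac65+\lambda)s.
\]
This proves \eqref{eq:mix}. The same bound holds for the sum $Z'$ of $2t$ independent copies of $Y$.

Let $\delta$ be the quantity to be bounded, and put $\hat\nu(z):=\E(-1)^{\langle z,Y\rangle}$. Jensen's inequality gives
\[
\delta^{2t}\le\E_Y\big(\E_Xf_1(X)(-1)^{\langle X,Y\rangle}\big)^{2t}
=\E\Big[\hat\nu(Z)\prod_{i=1}^{2t}f_1(X_i)\Big]\le\E|\hat\nu(Z)|.
\]
The variable $Z$ is a sum of two independent and identically distributed terms, so its most likely value is $0$ by the Cauchy--Schwarz inequality. A second use of Jensen's inequality, followed by Fourier inversion, gives
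\[
\delta^{4t^2}\le\E\hat\nu(Z)^{2t}\le\P(Z=0)\sum_z\hat\nu(z)^{2t}=2^r\,\P(Z=0)\,\P(Z'=0)\le2^{-0.6r}.
\]
The theorem follows because $0.15/t^2\ge c_0\alpha^2$.

\section{Proof of Theorem \ref{thm:decomp}}\label{app:decomp}

We alternate between two refinements. One is a greedy partition into spread sets, analogous to the density-restoring partition of \cite{GPW}; see \cite{KM} for spreadness with respect to subspaces. The other removes a form of low rank, as in the regularization of polynomials \cite{GT}. For a nonempty set $\calA\subseteq\F^n$, define
\[
\phi(\calA):=\log|\calA|-\alpha\dim U_{\calA}.
\]

\begin{lem}\label{lem:partition}
Every partition of $\calA$ into at most $2^{r_0}$ classes has a refinement into $\alpha$-spread sets in which the parts $\calA'$ with $\phi(\calA')<\phi(\calA)-2r_0$ cover at most $2^{-r_0}|\calA|$ points.
\end{lem}

\begin{IEEEproof}
Within each class, repeatedly remove a nonempty subset $\calA'$ of the remaining points for which $\phi$ is largest. If $V\subseteq U_{\calA'}$ is a subspace and $\calS:=\calA'\cap(x+V)$ is nonempty, then
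\[
\log|\calS|-\alpha\dim V\le\phi(\calS)\le\phi(\calA').
\]
This says that $\calA'$ is $\alpha$-spread.

Let $\mathcal R$ be the set of remaining points of the class just before $\calA'$ is removed. Then $\phi(\calA')\ge\phi(\mathcal R)\ge\log|\mathcal R|-\alpha\dim U_{\calA}$. So $\phi(\calA')<\phi(\calA)-2r_0$ forces $|\mathcal R|<2^{-2r_0}|\calA|$. Hence such parts cover fewer than $2^{-2r_0}|\calA|$ points in each class. Summing over the classes proves the lemma.
\end{IEEEproof}

Consider a rectangle $\calA\times\calB$ and a partition of each side into at most $2^{r_0}$ classes. To \emph{refine} the rectangle means to apply Lemma \ref{lem:partition} to both sides, discard the exceptional parts, and form all products of the parts that remain. This discards at most a fraction $2\cdot2^{-r_0}$ of the rectangle. The new rectangles have spread sides, and $\phi$ drops by at most $2r_0$ on each side.

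For $\xi\in\F^M$, put $\beta_\xi(x,y):=\langle\xi,b(x,y)\rangle$. Call a rectangle $\calA\times\calB$ with spread sides \emph{regular} if every $\beta_\xi$ either is constant on $\calA\times\calB$ or has rank at least $r_0$ on $U_{\calA}\times U_{\calB}$.

Begin by refining $\calA_0\times\calB_0$ with the trivial partitions. Suppose that a current rectangle $\calA\times\calB$ is not regular. Choose a form $\beta=\beta_\xi$ that is nonconstant on it and has rank at most $r_0-1$ on $U_{\calA}\times U_{\calB}$. In the notation of \eqref{eq:split}, partition $\calA$ by the value of $(\sigma(x+x_0),\beta(x,y_0))$, and partition $\calB$ by the value of $(\sigma'(y+y_0),\beta(x_0,y))$. Each side has at most $2^{r_0}$ classes. Refine the rectangle with these partitions. By \eqref{eq:split}, $\beta$ is constant on every new rectangle.

The vectors $\xi$ for which $\beta_\xi$ is constant on a given rectangle form a subspace of $\F^M$. Each of the steps just described enlarges this subspace strictly. So after at most $M+1$ rounds of refinement in all, every remaining rectangle is regular. The discarded fraction is at most $2(M+1)2^{-r_0}$.

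It remains to check the three properties for a final rectangle $\calA\times\calB$. We have
\[
\dim U_{\calA}\ge\log|\calA|\ge\phi(\calA)\ge k-\alpha n-2(M+1)r_0\ge k/2,
\]
and the same holds for $\calB$. This is Property 1.

For $x,x'\in\calA$ and $y,y'\in\calB$, the vector
\[
b(x+x',y+y')=b(x,y)+b(x,y')+b(x',y)+b(x',y')
\]
lies in the direction of $R^*$. Property 2 follows by bilinearity.

If $\beta_\xi$ is constant on the rectangle, then $\langle\xi,R^*\rangle$ equals the same constant. Otherwise $\langle\xi,R^*\rangle$ is a uniform bit, and Corollary \ref{cor:bias} applies with rank at least $r_0$. In both cases,
\[
\big|\E(-1)^{\langle\xi,b(X,Y)\rangle}-\E(-1)^{\langle\xi,R^*\rangle}\big|\le2^{-c_0\alpha^2r_0}.
\]
The indicator of a coset $z_0+V$ is the average of the functions $z\mapsto(-1)^{\langle\xi,z+z_0\rangle}$ over $\xi\in V^\perp$. This gives Property 3.

\section{Proof of Proposition \ref{prop:map}}\label{app:map}

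Passing to subspaces, we may assume that $\dim U=\dim U'=4h$. Let $\overline U,\overline U'\subseteq\F_q^n$ be their spans over $\F_q$, which have the same dimension $4h$. Formula \eqref{eq:map} extends $b_i$ to an $\F_q$-bilinear map. It suffices to show that, for some $i$, the values of $b_i$ on $\overline U\times\overline U'$ span $\F_q^\ell$. Dimensions in this appendix are over $\F_q$.

Put $C_i(f):=(f(\gamma^{5hi+s}))_{0\le s<5h}$. Let $\delta_i$ and $\delta_i'$ be the dimensions of the kernels of $C_i$ on $\overline U$ and $\overline U'$. We first bound these by the folded Wronskian argument of \cite{GK,FG}.

Choose a basis $f_1,\dots,f_{4h}$ of $\overline U$ consisting of monic polynomials with distinct degrees $n_1,\dots,n_{4h}$, and let
\[
W(Z):=\det\big(f_j(\gamma^sZ)\big)_{0\le s<4h,\ 1\le j\le4h}.
\]
The coefficient of $Z^{n_1+\dots+n_{4h}}$ in $W$ is the Vandermonde determinant of the distinct elements $\gamma^{n_j}$. So $W$ is nonzero, and its degree is less than $4hn$.

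Let $0\le i<K$ and $0\le s'\le h$. At $Z=\gamma^{5hi+s'}$, the matrix defining $W$ uses only evaluation points of $C_i$. It therefore has corank at least $\delta_i$ there, so this point is a root of $W$ of multiplicity at least $\delta_i$. These $K(h+1)$ points are distinct by \eqref{eq:K}. Hence $(h+1)\sum_i\delta_i<4hn$, which gives $\sum_i\delta_i\le4n$. Likewise $\sum_i\delta_i'\le4n$. Since $K\ge8n/h$, some $i$ has $\delta_i+\delta_i'\le h$. For this $i$,
\begin{equation}\label{eq:dims}
\dim C_i(\overline U)+\dim C_i(\overline U')\ge7h.
\end{equation}

We finish with a dimension count like that of \cite{YAC}. Suppose that the values of $b_i$ do not span $\F_q^\ell$. Then there is a nonzero polynomial $p$ of degree less than $\ell$ such that
\[
\sum_{s=0}^{5h-1}p(\gamma^s)v_sv_s'=0\qquad\text{for all }v\in C_i(\overline U),\ v'\in C_i(\overline U').
\]
Let $\Lambda$ be the diagonal matrix with entries $p(\gamma^s)$. It has at most $\ell-1<2h$ zeros on its diagonal. The subspaces $\Lambda C_i(\overline U)$ and $C_i(\overline U')$ of $\F_q^{5h}$ are orthogonal, so their dimensions add up to at most $5h$. By \eqref{eq:dims}, they add up to more than $7h-2h=5h$, a contradiction.

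The last assertion of the proposition holds because vectors that are independent over $\F_q$ are also independent over $\F$.

\section{Proof of Proposition \ref{prop:short}}\label{app:short}

\emph{Parameters:} We have $e=O(\log n)=O(d)$ and $2^{d'}\le16L^4e^2=O(d^6)$. Hence
\[
P=O(Kd^6),\qquad\ell=O(Kd^7),\qquad M=O(K^2d^8).
\]
Put $\alpha:=k/(4n)$ and $r_0:=\lceil2\ell/(c_0\alpha^2)\rceil$. By \eqref{eq:K}, $1/\alpha\le K$, so $r_0=O(K^3d^7)$. Thus
\[
8(M+1)r_0=O\big((n/k)^5d^{15}\big).
\]
By \eqref{eq:range}, $(n/k)^5d^{15}\le k/C_1^6$. So $8(M+1)r_0\le k$ if $C_1$ is large enough. In particular, $\ell\le k/8$ and $P,M\le n$. The generator $\gamma$ can be found by exhaustive search, and the tree has fewer than $2n$ nodes. Hence $\Ext_0$ is explicit.

\emph{The tree on affine sources:} The following lemma adapts the merging argument of \cite{Rao09}.

\begin{lem}\label{lem:tree}
Let $R^*$ be an affine source in $\F^M$ of dimension at least $\ell$. Suppose that the query of some leaf maps the direction of $R^*$ onto a space of dimension at least $L/4$. Then $T(R^*)$ is $\epsilon_1$-close to uniform, where
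\[
\epsilon_1:=(\log P+1)\big(2^{-d}+2Mg2^{-d/2}\big).
\]
\end{lem}

\begin{IEEEproof}
Number the levels of the tree from $0$ at the leaves to $J:=\log P$ at the root. Let $\mathcal H_j$ be the list of all answers at levels below $j$, so that $\mathcal H_0$ is empty. The queries at level $j$ are determined by $\mathcal H_j$.

Each value of $\mathcal H_j$ is described by linear equations in $R^*$. So, conditioned on $\mathcal H_j$, the variable $R^*$ is an affine source; call its direction $V_j$. The whole tree has $(2P-1)L=\ell-L$ answer bits, so $\dim V_j\ge L$. The space $V_{j+1}$ is the intersection of $V_j$ with the kernels of the queries at level $j$. It is therefore determined by $\mathcal H_j$, and does not depend on the answers at level $j$.

Let $v_0$ be the leaf in the hypothesis, and let $v_j$ be its ancestor at level $j$. Let $\mathcal E_j$ be the event that the query of $v_j$ maps $V_j$ onto a space of dimension at least $L/4$. This event is determined by $\mathcal H_j$, and $\mathcal E_0$ holds by hypothesis.

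Condition on a value of $\mathcal H_j$ for which $\mathcal E_j$ holds. The answer of $v_j$ is then an affine source of dimension at least $L/4$. By Lemma \ref{lem:aff}, the label $w$ of $v_j$ is $2^{-d}$-close to uniform. Suppose that $j<J$. The space $V_{j+1}$ is fixed under the conditioning, so Lemma \ref{lem:guv} shows that
\[
\dim\Phi_w(V_{j+1})\ge gd/2=L/4
\]
except with probability $2^{-d}+2Mg2^{-d/2}$. The map $\Phi_w$ is one half of the query of $v_{j+1}$. So this inequality implies $\mathcal E_{j+1}$, whatever the label of the other child is.

It follows that $\mathcal E_J$ fails with probability at most $J(2^{-d}+2Mg2^{-d/2})$. Conditioned on $\mathcal E_J$, the label of the root is $2^{-d}$-close to uniform.
\end{IEEEproof}

\emph{Completion of the proof:} It suffices to consider sources that are uniform on sets $\calA_0,\calB_0$ of size $2^k$. Apply Theorem \ref{thm:decomp} to $b$ with the above $r_0$. Fix one of the resulting rectangles, and let $X,Y,R^*$ be as in that theorem.

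By Properties 1 and 2 and Proposition \ref{prop:map}, there is an index $i$ such that, for every $\ell'\le\ell$, the first $\ell'$ entries of the $i$-th block of $R^*$ form an affine source of dimension at least $\ell'$. Taking $\ell'=\ell$ shows that $R^*$ has dimension at least $\ell$.

Now take $\ell'=L\ge g'd'/2$ and apply Lemma \ref{lem:guv} to the maps $\Phi'_{w'}$. The number of exceptional seeds is at most
\[
2Leg'2^{d'/2}\le2L^2e2^{d'/2}<2^{d'}.
\]
So some leaf $(i,w')$ maps the direction of $R^*$ onto a space of dimension at least $g'd'/2\ge L/4$. By Lemma \ref{lem:tree}, $T(R^*)$ is $\epsilon_1$-close to uniform.

The possible lists of all answers partition $\F^M$ into at most $2^\ell$ affine subspaces, and $T$ is constant on each of them. By Property 3, each of these subspaces has the same probability under $b(X,Y)$ as under $R^*$, up to $2^{-c_0\alpha^2r_0}\le2^{-2\ell}$. Hence $T(b(X,Y))$ is $2^{-\ell}$-close to $T(R^*)$.

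Averaging over the rectangles, we find that the error of $\Ext_0$ is at most
\[
2(M+1)2^{-r_0}+2^{-\ell}+\epsilon_1.
\]
Since $r_0\ge\ell\ge d$ and $P,M\le n$, this is $O(n^22^{-d/2})$. As $d\ge C_1\log n$, it is at most $2^{-d/4}$ when $C_1$ is large enough.

\end{document}
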